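\documentclass[journal,draftcls,onecolumn,12pt,twoside]{IEEEtran}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\gf}{{\mathrm{GF}}}
\newcommand{\C}{{\mathcal{C}}}
\newcommand{\cS}{{\mathcal{S}}}

\begin{document}

\title{The MDS conjecture in odd characteristic for dimensions up to a constant fraction of the field size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Cyclic maximum distance separable (MDS) codes of length $q+1$ exist over every finite field $\gf(q)$.
The MDS conjecture asserts that, apart from known exceptions, no linear MDS code is longer. For a fixed
characteristic, it has been known only when the dimension $k$ is within $O(\sqrt q)$ of $0$ or $q$.
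In this paper the conjecture is proved for every odd prime power $q$ and every $k$ with
$2\le k\le q-1$ and $\min\{k-2,q-k\}\le q/500$. In this range, every MDS code of length $q+1$ is shown
to be a generalized Reed-Solomon code. For all other dimensions, the classical bound $n\le q+k-1$ on the
length is improved by a term linear in $q$.
\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$. A linear code of length $n$, dimension $k$ and minimum distance $d$
over $\gf(q)$ satisfies $d\le n-k+1$, and is called \emph{maximum distance separable} (MDS) when equality
holds. Equivalently, any $k$ columns of a generator matrix are linearly independent. The dual of an MDS
code is MDS. Two codes are \emph{equivalent} if one is obtained from the other by permuting and rescaling
coordinates.

Tang, Wang and Ding \cite{TWD} obtained good quaternary codes and $3$-designs from a classical family of
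cyclic MDS codes of length $q+1$, with $q=4^h$. Such a family exists for every $q$. The basic question about
it is whether longer MDS codes exist. The \emph{MDS conjecture}, which goes back to Segre \cite{Segre55b},
says that an $[n,k]$ MDS code with $2\le k\le q-1$ has $n\le q+1$, unless $q$ is even and
$k\in\{3,q-1\}$. Segre also asked when a code of length $q+1$ must be a generalized Reed-Solomon code.

For odd $q$, Segre \cite{Segre55a} answered both questions for $k=3$. Ball \cite{Ball12} proved the
conjecture for $k\le p$, and hence for prime fields. For other fields of odd order, the best ranges known
to us are the following (see the survey \cite{BL19}).
\begin{itemize}
\item $k\le 2p-2$, by Ball and De Beule \cite{BDB12}.
\item $k\le \sqrt q-\sqrt q/p+2$ for square $q$, by Ball and Lavrauw \cite{BL18}. This improved results
of Thas \cite{Thas68} and of Hirschfeld and Korchm\'aros \cite{HK96}.
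\item $k\le \sqrt{pq}/4-O(p)$ for non-square $q$, by Voloch \cite{Voloch91}.
\end{itemize}
Each range has a dual range near $q$. All of them have size $O(q^{2/3})$ when $q$ is not prime, and size
$O(\sqrt q)$ when $p$ is fixed. The last two are proved by projecting the columns to a plane and showing
that they lie on a conic. For square $q$ that method cannot go beyond the order $\sqrt q$, since the plane
contains sets of $q-\sqrt q+1$ points, no three collinear, that lie on no conic \cite{BL19}.

The purpose of this paper is to prove the MDS conjecture for all odd $q$ in a range of dimensions that is
linear in $q$, and to identify the longest codes in that range. The results are Theorems \ref{thm-structure}
and \ref{thm-mds}. Fields of even order are not covered.

The proof starts from the hypersurface that Segre \cite{Segre67} and Blokhuis, Bruen and Thas \cite{BBT90}
attached to a long MDS code. We do not rule out a single exceptional plane projection. We show instead that
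different exceptional projections need almost disjoint sets of points on this hypersurface, and that there
are too few such points. The disjointness comes from a bound on the number of tangencies between curves on a
surface. The idea of bounding tangencies by interpolating a differential equation and then differentiating
it is due to Ellenberg, Solymosi and Zahl \cite{ESZ16}. Their bound has order $N^{3/2}$ for $N$ curves. In
our situation it can be made linear in $N$, and this is what gives a linear range of dimensions.

\section{Reed-Solomon codes, cyclic MDS codes and plane projections}\label{sec-prelim}

Let $z_1,\dots,z_n\in\gf(q)^2$ be pairwise linearly independent, so that $n\le q+1$, and let
$\lambda_1,\dots,\lambda_n\in\gf(q)^*$. For $k\le n$, the vectors
$(\lambda_1g(z_1),\dots,\lambda_ng(z_n))$, where $g$ runs over the binary forms of degree $k-1$, make up a
\emph{generalized Reed-Solomon} (GRS) code. GRS codes are MDS and their duals are GRS codes \cite{MS77}.
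Any two GRS codes of length $q+1$ and the same dimension are equivalent.

Let $\beta\in\gf(q^2)$ have order $q+1$, and let $1\le h\le (q+1)/2$. Since $\beta^q=\beta^{-1}$, the
polynomial $\prod_{|i|<h}(x-\beta^i)$ has coefficients in $\gf(q)$. Denote by $\C_h$ the cyclic code of
length $q+1$ with this check polynomial. Its zeros are $\beta^h,\dots,\beta^{q+1-h}$. By the BCH bound,
$\C_h$ is a $[q+1,2h-1]$ MDS code. For even $q$ this is the family used in \cite{TWD}.

Now let $\C$ be any $[n,k]$ MDS code with $k\ge4$ and $n\ge k+2$. Let $X\subset V=\gf(q)^k$ be the set of
columns of a generator matrix. We write $A+u$ and $A-u$ for adding and removing a column $u$. If
$P\subset X$ and $|P|=k-3$, then the images of $X\setminus P$ in $V/\langle P\rangle$ are $n-k+3$ points
of a projective plane, no three collinear. We call $P$ \emph{classical} if these points lie on a conic.

The next lemma is well known in other forms \cite{KM89,RL89}. A proof is included because it is short.

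\begin{lemma}\label{lem-classical}
With the notation above, the following hold.
\begin{enumerate}
\item If every $(k-3)$-subset of $X$ is classical, then $\C$ is a GRS code.
\item Let $T\subset X$ and $|T|=k-4$. If $T+u$ is classical for two columns $u\notin T$, then it is
classical for all $u\notin T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take any $k$ columns as a basis of $V$. The other columns form a $k\times(n-k)$ matrix $(x_{ij})$ whose
entries and $2\times2$ minors are nonzero. Put $Y=(1/x_{ij})$. Any two rows of $Y$ are linearly
independent, and so are any two columns. The conics through the three coordinate points of a plane have
equations $c_1x_2x_3+c_2x_1x_3+c_3x_1x_2=0$. Hence the set obtained by removing three vectors from the basis
is classical if and only if the three corresponding rows of $Y$ are linearly dependent.

1) Here $Y$ has rank $2$. So $1/x_{ij}=\det(a_i,b_j)$ for some $a_i,b_j\in\gf(q)^2$, and these $n$ vectors
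are pairwise linearly independent. The forms $g_i(z)=\prod_{l\ne i}\det(a_l,z)$ are a basis of the binary
forms of degree $k-1$. The vector $(g_1(z),\dots,g_k(z))$ is a nonzero multiple of the $i$-th basis vector
at $z=a_i$, and of the $j$-th column of $(x_{ij})$ at $z=b_j$. Thus $\C$ is a GRS code.

2) Let $T+u$ and $T+v$ be classical, and let $w$ be a third column outside $T$. Use a basis
$T\cup\{u,v,w,w'\}$. The rows of $Y$ indexed by $u$ and $v$ lie in the span of the rows indexed by $w$ and
$w'$. So the rows indexed by $u,v,w'$ are dependent, and $T+w$ is classical.
\end{proof}

\section{The hypersurface of a long MDS code}\label{sec-hypersurface}

In Sections \ref{sec-hypersurface} to \ref{sec-solid}, $q$ is odd and $\C$ is an $[n,k]$ MDS code with
$k\ge4$ and column set $X$. We put
$$
t=q+k-1-n,\qquad M=q+2-t,\qquad N=M+1,
$$
and assume that
\begin{equation}\label{eqn-assume}
t\le q/500 .
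\end{equation}
Length $q+1$ corresponds to $t=k-2$, and greater lengths to $t\le k-3$.

Let $K$ be the algebraic closure of $\gf(q)$. We work in the $(k-1)$-dimensional projective space of linear
functionals $y$ on $V\otimes K$. Each $u\in X$ gives a linear form $L_u(y)=y(u)$. For $A\subset X$, let
$\Pi_A$ be the subspace defined by $L_a=0$ for all $a\in A$. We call $\Pi_A$ a \emph{node}, an
\emph{$X$-line}, an \emph{$X$-plane} or an \emph{$X$-solid} when $|A|$ is $k-1$, $k-2$, $k-3$ or $k-4$,
respectively. An $X$-solid contains $N$ $X$-planes, and an $X$-plane contains $M$ $X$-lines.

An $X$-line has $q+1$ points over $\gf(q)$, and $n-k+2=q+1-t$ of them are nodes. In particular, $t\ge0$.
The other $t$ points are called its \emph{holes}. A hole lies on exactly $k-2$ of the hyperplanes $L_u=0$,
and so on exactly one $X$-line. Up to scalars, nodes are the codewords of minimum weight $d$, and holes are
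the codewords of weight $d+1$.

For an ordered $(k-1)$-subset $C$ of $X$, the node $\Pi_C$ is represented by $y_C=\det(C,\cdot)$. Define
$$
\alpha(C)=\prod_{v\in X\setminus C}L_v(y_C)^{-1}.
$$
This product has $q-t$ factors. Hence interchanging two elements of $C$ multiplies $y_C$ by $-1$ and
$\alpha(C)$ by $(-1)^{t+1}$.

The next two lemmas are versions of Segre's lemma of tangents and of the hypersurface theorem of
\cite{Segre67,BBT90}; compare \cite{Ball12,BL19}. We give proofs, as the signs matter.

\begin{lemma}\label{lem-tangent}
For each ordered $(k-2)$-subset $A$ of $X$, there is a form $\phi_A$ of degree $t$ on $\Pi_A$ that has a
simple zero at each hole and satisfies $\phi_A(y_{(A,u)})=\alpha(A,u)$ for all $u\in X\setminus A$.
\end{lemma}

\begin{proof}
Choose $e,e'\in V$ with $\det(A,e,e')=1$, and use the coordinates $y_0=y(e)$ and $y_1=y(e')$ on $\Pi_A$.
The form $y_0y_1^q-y_0^qy_1$ has a simple zero at each point over $\gf(q)$. So we can define $\phi_A$ by
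\begin{equation}\label{eqn-phi}
\phi_A\prod_{v\in X\setminus A}L_v=y_0y_1^q-y_0^qy_1 .
\end{equation}
Let $u\equiv\lambda e+\mu e'$ modulo $\langle A\rangle$. Then $L_u=\lambda y_0+\mu y_1$ and
$y_{(A,u)}=(-\mu,\lambda)$. At this vector the right side of (\ref{eqn-phi}) has gradient $(\lambda,\mu)$,
and the left side has gradient $\phi_A(y_{(A,u)})\,\alpha(A,u)^{-1}(\lambda,\mu)$. The claim follows.
\end{proof}

\begin{lemma}\label{lem-Phi}
There is a form $\Phi$ of degree $2t$ whose restriction to each $X$-line $\Pi_A$ is $\phi_A^2$. Its
restriction to an $X$-plane is never the square of a form over $K$.
\end{lemma}

\begin{proof}
Since $3t\le q$, we may choose $X_0\subseteq X$ with $|X_0|=2t+k-1$. Put
$$
\Phi=\sum_{C\subseteq X_0,\ |C|=k-1}\alpha(C)^2\prod_{v\in X_0\setminus C}\frac{L_v}{L_v(y_C)} .
$$
No term depends on the ordering of $C$, and $\Phi(y_C)=\alpha(C)^2$ for $C\subseteq X_0$. Suppose this
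equality holds whenever $|C\setminus X_0|\le i$. Let $|A|=k-2$ and $|A\setminus X_0|\le i$. Then $\Phi$ and
$\phi_A^2$ agree at $y_{(A,u)}$ for all $u\in X_0\setminus A$. There are at least $2t+1$ such $u$, so
$\Phi=\phi_A^2$ on $\Pi_A$. This gives the equality whenever $|C\setminus X_0|\le i+1$. The first statement
follows by induction.

Suppose that $\Phi=\Psi^2$ on an $X$-plane $\Pi_P$, and order $P$. For each $u\notin P$ we have
$\Psi=\epsilon_u\phi_{(P,u)}$ on $\Pi_{P+u}$, with $\epsilon_u=\pm1$. For distinct $u,v\notin P$,
$$
\epsilon_u\,\alpha(P,u,v)=\Psi(y_{(P,u,v)})=(-1)^t\Psi(y_{(P,v,u)})
=(-1)^t\epsilon_v\,\alpha(P,v,u)=-\epsilon_v\,\alpha(P,u,v).
$$
Thus $\epsilon_u=-\epsilon_v$ for all distinct $u,v$. This is impossible for three columns, as $q$ is odd.
\end{proof}

In particular, $t\ge1$. It then follows from (\ref{eqn-assume}) that
\begin{equation}\label{eqn-sizes}
q\ge500,\qquad M>499t,\qquad M\ge500,\qquad M\ge0.998(q+1).
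\end{equation}

A nonzero form over $K$ can be written as $\Xi\Theta^2$ with $\Xi$ square-free. The form $\Xi$ is unique up
to a scalar and is called the \emph{odd part}. We use the same letter for a plane curve and its equation.

\begin{lemma}\label{lem-odd}
Let $\Pi$ be an $X$-plane or an $X$-solid, and let $\Xi$ be the odd part of $\Phi|_\Pi$.
\begin{enumerate}
\item The degree of $\Xi$ is $2r$ for an integer $r$ with $1\le r\le t$. On each $X$-line in $\Pi$, the
form $\Xi$ has exactly $r$ zeros. They are holes, and each has multiplicity exactly $2$.
\item If $\gamma$ is an irreducible curve in an $X$-plane and $\Phi$ vanishes on $\gamma$, then $\gamma$
contains at least $(M/2)\deg\gamma$ holes.
\end{enumerate}
\end{lemma}

\begin{proof}
On an $X$-line we have $\Xi\Theta^2=\phi_A^2$, where $\phi_A$ is square-free. So $\Theta$ divides $\phi_A$
on this line, and $\Xi=(\phi_A/\Theta)^2$ there. Lemma \ref{lem-Phi} gives $r\ge1$. This proves 1). On each
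of the $M$ $X$-lines of the plane, $\gamma$ divides $\phi_A^2$, so it has at least $(\deg\gamma)/2$ distinct
zeros. Different $X$-lines have different holes, and 2) follows.
\end{proof}

For an $X$-plane $\Pi_P$, we denote the odd part of $\Phi|_{\Pi_P}$ by $\Gamma_P$ and its degree by $2r_P$.

\begin{example}
Let $\C$ be a GRS code of length $q+1$, so that $t=k-2$. Identify $y$ with a binary form of degree $k-1$.
The holes of $\Pi_A$ are the forms that have simple roots at all points of $A$ except one, where the root is
double. Up to a scalar, $\Phi$ is the discriminant. For $a\in A$, the curve $\Gamma_{A-a}$ is a conic, and
the only hole of $\Pi_A$ on it is the one with double root $a$. So the $k-2$ curves $\Gamma_{A-a}$ pass
through $k-2$ different holes of $\Pi_A$.
\end{example}

Section \ref{sec-solid} shows that this disjointness holds approximately for every long MDS code.

\section{The plane sections of the hypersurface}\label{sec-plane}

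We use the Weil bound in the following form \cite{AP96}: an absolutely irreducible plane curve of degree
$\delta$ over $\gf(q)$, possibly singular, has at most $q+1+(\delta-1)(\delta-2)\sqrt q$ points over
$\gf(q)$. The argument for the next lemma is Segre's \cite{Segre67}.

\begin{lemma}\label{lem-gap}
If $P$ is not classical, then $r_P\ge0.248\sqrt q$.
\end{lemma}

\begin{proof}
Let $\gamma$ be an irreducible component of $\Gamma_P$, and let $\delta$ be its degree. By Lemma
\ref{lem-odd}, a simple intersection of $\gamma$ with an $X$-line is a hole that also lies on another
component of $\Gamma_P$. By B\'ezout's theorem there are at most $2t\delta$ such holes.

\subsubsection*{The case $\delta=1$}
Every $X$-line in $\Pi_P$ meets $\gamma$ simply. Hence $M\le2t$, contrary to (\ref{eqn-sizes}).

\subsubsection*{The case $\delta=2$}
An $X$-line that is not tangent to $\gamma$ meets it simply in two points. So at least $M-2t$ of the
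$X$-lines are tangent to $\gamma$. The $X$-lines of $\Pi_P$ are dual to the points of $X\setminus P$ in
$V/\langle P\rangle$. Hence at least $M-2t$ of these points lie on the dual conic, which is therefore
defined over $\gf(q)$. Since $P$ is not classical, one of the points, say $z$, is off this conic. At most two
tangents pass through $z$. So the $q+1$ rational points of the conic are covered by at most $(q+3)/2$ lines
through $z$. Each such line contains at most one other point of $X\setminus P$. This gives
$q+2-3t\le(q+3)/2$, contrary to (\ref{eqn-assume}).

\subsubsection*{The case $\delta\ge3$}
By Lemma \ref{lem-odd}, $\gamma$ has at least $\delta M/2$ points over $\gf(q)$. If $\gamma$ were not
defined over $\gf(q)$, these points would also lie on its Frobenius conjugate. Then $M/2\le\delta\le2t$,
which is false. So the Weil bound applies, and with (\ref{eqn-sizes}) it gives
$$
(0.499\,\delta-1)(q+1)\le(\delta-1)(\delta-2)\sqrt q .
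$$
For $\delta\ge3$ we have $0.499\,\delta-1\ge0.497(\delta-2)$. Hence $2r_P\ge\delta>0.497\sqrt q$.
\end{proof}

\section{The solid sections of the hypersurface}\label{sec-solid}

Throughout this section we fix an $X$-solid $\Pi_T$. The letters $u$ and $v$ denote distinct elements of
$X\setminus T$.

\subsection{The holes on the surface}

Let $\Xi$ be the odd part of $\Phi|_{\Pi_T}$, let $2D$ be its degree, and let $\cS$ be the surface $\Xi=0$.
Then $1\le D\le t<M/499$. Write
$$
H_u=\Pi_{T+u},\qquad \ell_{uv}=H_u\cap H_v,\qquad \Gamma_u=\Gamma_{T+u},\qquad r_u=r_{T+u}.
$$
The forms $\Xi$ and $\Phi$ differ by a square factor, so their restrictions to $H_u$ have the same odd part.
Thus
$$
\Xi|_{H_u}=\Gamma_u\Psi_u^2,\qquad \deg\Psi_u=\psi_u:=D-r_u .
$$
By Lemma \ref{lem-odd}, the line $\ell_{uv}$ has exactly $D$ holes on $\cS$. Exactly $r_u$ of them lie on
$\Gamma_u$, and the other $\psi_u$ lie on $\Psi_u$. No line $\ell_{uv}$ is contained in $\cS$.

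Let $e_{uv}$ be the number of holes of $\ell_{uv}$ that lie on both $\Gamma_u$ and $\Gamma_v$. We call such
a hole a \emph{contact}. A contact is \emph{regular} if it is a smooth point of both curves. Summing over
all $\binom N2$ lines $\ell_{uv}$, define
\begin{itemize}
\item $E$, the number of contacts;
\item $B$, the number of contacts that are not regular;
\item $G$, the number of holes of the lines $\ell_{uv}$ that lie on both $\Psi_u$ and $\Psi_v$.
\end{itemize}
On each line, count the $D$ holes by inclusion and exclusion. Adding the results gives
$\binom N2D=E-G+M\sum_u\psi_u$, that is,
\begin{equation}\label{eqn-psi}
\sum_u\psi_u=\frac{ND}{2}-\frac{E-G}{M}.
\end{equation}

\begin{lemma}\label{lem-singular}
We have $B\le2ND^2$ and $G\le4MD^2$.
\end{lemma}

\begin{proof}
The reduced plane curve $\Gamma_u$ has at most $\binom{2r_u}{2}\le2D^2$ singular points. This gives the
bound on $B$.

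At a hole on $\Psi_u$ and $\Psi_v$, the differential of $\Xi$ vanishes on both $H_u$ and $H_v$. So the hole
is a singular point of $\cS$. Since $\Xi$ is square-free and $K$ is perfect, a general linear combination
$\Xi'$ of its partial derivatives has no factor in common with $\Xi$. The singular points of $\cS$ lie on
the curve $\Xi=\Xi'=0$, whose irreducible components have total degree less than $4D^2$. Let $\gamma$ be one
of these components. It lies in at most one plane $H_u$, because no $\ell_{uv}$ lies in $\cS$. If it lies in
one, then each hole on $\gamma$ lies in one of the other $M$ planes, and there are at most $M\deg\gamma$
such holes. Otherwise, since each hole lies in two planes, there are at most
$(N/2)\deg\gamma\le M\deg\gamma$. This gives the bound on $G$.
\end{proof}

\begin{lemma}\label{lem-vanish}
If a form $w$ on $\Pi_T$ of degree less than $M/2$ vanishes at all holes on $\cS$, then $\Xi$ divides $w$.
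\end{lemma}

\begin{proof}
By Lemma \ref{lem-odd} and B\'ezout's theorem, $w$ vanishes on every irreducible curve in $\cS\cap H_u$.
Let $\cS'$ be an irreducible component of $\cS$, of degree $\delta$. It meets each $\ell_{uv}$ in at least
$\delta/2$ distinct points, so the reduced curve $\cS'\cap H_u$ has degree at least $\delta/2$. These $N$
curves have no common component. Hence $w$ vanishes on a curve in $\cS'$ of degree at least
$N\delta/2>\delta\deg w$, and therefore on $\cS'$.
\end{proof}

\subsection{A differential equation for the curves $\Gamma_u$}

Suppose that $y$ is a regular contact on $\ell_{uv}$. Then $\Xi|_{H_u}$ and $\Xi|_{H_v}$ have nonzero
differentials at $y$. So $\cS$ is smooth at $y$, and its tangent plane is neither $H_u$ nor $H_v$.

Choose affine coordinates $x_1,x_2,x_3$ on $\Pi_T$ over $K$ with the following properties.
\begin{itemize}
\item No hole is at infinity.
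\item The functions $x_1,x_2$ are affine coordinates on every $H_u$, and on the tangent plane of $\cS$ at
every regular contact.
\item The function $x_1$ is nonconstant on every $\ell_{uv}$.
\end{itemize}
A general choice has these properties, because $K$ is infinite. By Lemma \ref{lem-odd}, no component of
$\cS$, $\Gamma_u$ or $\Psi_u$ lies at infinity. For a hole $y$ on $\ell_{uv}$, let $s_y$ be the slope
$dx_2/dx_1$ of $\ell_{uv}$.

Let $a$ be the largest integer with $a+4D-2<M/2$. Let $U$ be the space of polynomials in $x_1,x_2,x_3$ of
degree at most $a$, taken modulo $\Xi$, that vanish on every curve $\Psi_u$ and at every contact that is not
regular. Every element of $U$ vanishes at all holes on $\cS$, except possibly at the regular contacts.

\begin{lemma}\label{lem-derivative}
Let $W(x,s)=w_0(x)+w_1(x)s+w_2(x)s^2$ with $w_0,w_1,w_2\in U$. If $W(y,s_y)=0$ for all regular contacts $y$,
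then $(\partial W/\partial s)(y,s_y)=0$ for all regular contacts $y$.
\end{lemma}

\begin{proof}
By the definition of $U$, we have $W(y,s_y)=0$ for every hole $y$ on $\cS$. Fix $u$, and let
$g(x_1,x_2)=0$ be the equation of $\Gamma_u$ in $H_u$. Let $g_1,g_2$ be the partial derivatives of $g$, and
consider on $H_u$ the polynomial
$$
\widetilde W=w_0g_2^2-w_1g_1g_2+w_2g_1^2 .
$$
Its degree is at most $a+4r_u-2<M/2$. Let $y$ be a hole of $\ell_{uv}$ on $\Gamma_u$. If $\Gamma_u$ is
singular at $y$, then $\widetilde W(y)=0$. Otherwise $\ell_{uv}$ is the tangent line at $y$, since it meets
$\Gamma_u$ there with multiplicity $2$. Then $g_2(y)\neq0$ and $s_y=-g_1(y)/g_2(y)$, so
$\widetilde W(y)=g_2(y)^2W(y,s_y)=0$. By Lemma \ref{lem-odd} and B\'ezout's theorem, $\widetilde W$ vanishes
on every component of $\Gamma_u$.

Now let $y$ be a regular contact on $\ell_{uv}$, and translate it to the origin. The completed local ring of
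$\cS$ at $y$ is $K[[x_1,x_2]]$, and we regard $w_0,w_1,w_2$ as elements of it. The curves $\Gamma_u$ and
$\Gamma_v$ are given near $y$ by power series $x_2=\eta_u(x_1)$ and $x_2=\eta_v(x_1)$.

Since $H_v$ is not tangent to $\cS$ at $y$, the function $L_v$ is a unit times $x_2-\eta_v(x_1)$. The order
of $L_v$ along $\Gamma_u$ is the intersection multiplicity of $\Gamma_u$ and $\ell_{uv}$ at $y$, which is
exactly $2$. So $\eta_u-\eta_v$ has order exactly $2$. As $q$ is odd, this gives
$$
\eta_u'(0)=\eta_v'(0)=s_y,\qquad \eta_u''(0)\ne\eta_v''(0).
$$
By the first paragraph, $W(x_1,\eta(x_1),\eta'(x_1))=0$ for both $\eta=\eta_u$ and $\eta=\eta_v$.
Differentiating at $x_1=0$, we obtain
$$
\frac{\partial W}{\partial x_1}+s_y\frac{\partial W}{\partial x_2}+\eta''(0)\frac{\partial W}{\partial s}=0
\qquad\text{at }(y,s_y)
$$
for both choices of $\eta$. Subtracting the two equations proves the lemma.
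\end{proof}

\begin{lemma}\label{lem-upper}
We have $3\dim U\le E-B$.
\end{lemma}

\begin{proof}
There are $E-B$ regular contacts. It suffices to show that the linear map sending $(w_0,w_1,w_2)\in U^3$ to
the values $W(y,s_y)$ at the regular contacts is injective. Suppose that all these values are zero. By Lemma
\ref{lem-derivative}, the same holds for $w_1+2w_2s$. Applying the lemma again, the same holds for $2w_2$.
Thus $w_2$ vanishes at all holes on $\cS$, and $w_2=0$ in $U$ by Lemma \ref{lem-vanish}. Then $w_1$ vanishes
at all holes on $\cS$, so $w_1=0$. Finally $w_0=0$ for the same reason.
\end{proof}

\subsection{The number of contacts}

\begin{proposition}\label{prop-contacts}
We have $E\le40ND^2$ and $\sum_ur_u\ge0.491ND$.
\end{proposition}

\begin{proof}
Put $b=a+1$, so that $M/2-4D+2\le b\le M/2$. The space of polynomials of degree at most $a$ modulo $\Xi$ has
dimension
$$
\binom{a+3}{3}-\binom{a+3-2D}{3}=\sum_{j=0}^{2D-1}\binom{b+1-j}{2}
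\ge\sum_{j=0}^{2D-1}\frac{b(b+1-2j)}{2}=Db(b+2-2D).
$$
Vanishing on $\Psi_u$ imposes at most $\binom{a+2}{2}-\binom{a+2-\psi_u}{2}\le b\psi_u$ linear conditions.
Using (\ref{eqn-psi}), we get
\begin{eqnarray*}
\dim U&\ge&Db(b+2-2D)-b\sum_u\psi_u-B\\
&=&Db\Big(b+2-2D-\frac N2\Big)+\frac{b(E-G)}{M}-B\\
&\ge&\frac{b(E-G)}{M}-6bD^2-B .
\end{eqnarray*}
Together with Lemmas \ref{lem-upper} and \ref{lem-singular}, this gives
$$
\Big(\frac{3b}{M}-1\Big)E\le2B+18bD^2+\frac{3bG}{M}\le4ND^2+9MD^2+6MD^2\le19ND^2 .
$$
Moreover $3b/M-1\ge1/2-12D/M\ge1/2-12/499>0.475$. Hence $E\le40ND^2$.

By (\ref{eqn-psi}) and Lemma \ref{lem-singular},
$$
\sum_ur_u=\frac{ND}2+\frac{E-G}{M}\ge\frac{ND}2-4D^2\ge\Big(\frac12-\frac4{499}\Big)ND\ge0.491ND .
$$
This completes the proof.
\end{proof}

For a $(k-3)$-subset $P$ of $X$, put $r^*_P=r_P$ if $P$ is not classical, and $r_P^*=0$ if it is. Put
$e^*_{T,u,v}=e_{uv}$ if neither $T+u$ nor $T+v$ is classical, and $e^*_{T,u,v}=0$ otherwise. From now on,
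sums over $u\ne v$ run over ordered pairs.

\begin{corollary}\label{cor-contacts}
For every $(k-4)$-subset $T$ of $X$,
$$
\sum_{u\ne v}e^*_{T,u,v}\le\frac{336}{N}\sum_{u\ne v}r^*_{T+u}\,r^*_{T+v}.
$$
\end{corollary}

\begin{proof}
If all sets $T+u$ are classical, both sides are zero. Otherwise at most one of them is classical, by Lemma
\ref{lem-classical}. Since $r_u\le D$ and $N\ge500$, Proposition \ref{prop-contacts} gives
$R:=\sum_ur^*_{T+u}\ge0.489ND$. Hence
$$
\sum_{u\ne v}r^*_{T+u}\,r^*_{T+v}\ge R(R-D)\ge0.489\cdot0.487\,N^2D^2\ge\frac{80}{336}N^2D^2 .
$$
The left side of the claimed inequality is at most $2E\le80ND^2$.
\end{proof}

\section{The length and the structure of long MDS codes}\label{sec-main}

We can now prove the first main result.

\begin{theorem}\label{thm-structure}
Let $q$ be odd and $k\ge4$. If an $[n,k]$ MDS code over $\gf(q)$ satisfies
$$
q+k-1-n\le\min\left\{\frac{q}{500},\ \frac{(k-3)\sqrt q}{13}\right\},
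$$
then it is a GRS code. In particular, $n\le q+1$.
\end{theorem}

\begin{proof}
Assumption (\ref{eqn-assume}) holds, so we may use the notation and results above. Suppose that the code is
not a GRS code. By Lemma \ref{lem-classical}, some $(k-3)$-subset is not classical. Define
$$
S_1=M\sum_Pr^*_P,\qquad S_2=\sum_T\sum_{u\ne v}r^*_{T+u}\,r^*_{T+v},\qquad
S_3=\sum_T\sum_{u\ne v}e^*_{T,u,v},
$$
where $P$ and $T$ run over the subsets of $X$ of sizes $k-3$ and $k-4$. Then $S_1>0$.

Fix an $X$-line $\Pi_A$. For a hole $y$ of this line, let $m(y)$ be the number of $u\in A$ such that $A-u$
is not classical and $y\in\Gamma_{A-u}$. By Lemma \ref{lem-odd} and the definition of a contact,
$$
\sum_ym(y)=\sum_{u\in A}r^*_{A-u},\qquad
\sum_ym(y)(m(y)-1)=\sum_{u\ne v\in A}e^*_{A-u-v,\,u,v}.
$$
The line has $t$ holes. The Cauchy-Schwarz inequality therefore gives
$$
\sum_{u\ne v\in A}r^*_{A-u}\,r^*_{A-v}\le\Big(\sum_ym(y)\Big)^2
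\le t\Big(\sum_{u\in A}r^*_{A-u}+\sum_{u\ne v\in A}e^*_{A-u-v,\,u,v}\Big).
$$
Now sum over all $A$. Each $P$ lies in $M$ sets $A$, and the triples $(A,u,v)$ correspond to the triples
$(T,u,v)$ by $T=A-u-v$. We obtain $S_2\le t(S_1+S_3)$. Corollary \ref{cor-contacts} gives
$S_3\le336S_2/N$, and $t/N<1/499$. Hence
\begin{equation}\label{eqn-upper}
0.326\,S_2\le tS_1 .
\end{equation}

We next bound $S_2$ from below. If $T+u$ is not classical, then by Lemma \ref{lem-classical} the set $T+v$
is not classical for at least $M-1$ columns $v\ne u$. For each of these, $r^*_{T+v}\ge0.248\sqrt q$ by Lemma
\ref{lem-gap}. Every $P$ can be written as $T+u$ in $k-3$ ways. Therefore
\begin{equation}\label{eqn-lower}
S_2\ge0.248\sqrt q\,(M-1)(k-3)\sum_Pr_P^*\ge0.998\cdot0.248\,(k-3)\sqrt q\,S_1 .
\end{equation}
By (\ref{eqn-upper}) and (\ref{eqn-lower}), $t\ge0.08(k-3)\sqrt q>(k-3)\sqrt q/13$. This contradicts the
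hypothesis.
\end{proof}

The second main result is the MDS conjecture in a linear range, together with the uniqueness of the longest
codes.

\begin{theorem}\label{thm-mds}
Let $q$ be odd, let $2\le k\le q-1$, and suppose that
$$
\min\{k-2,\ q-k\}\le q/500 .
$$
Then every $[n,k]$ MDS code over $\gf(q)$ has $n\le q+1$, and every $[q+1,k]$ MDS code over $\gf(q)$ is a
GRS code.
\end{theorem}

\begin{proof}
Suppose first that $k-2\le q/500$. The case $k=2$ is immediate. The case $k=3$ is Segre's theorem
\cite{Segre55a}: for odd $q$, a set of points of the plane with no three collinear has at most $q+1$ points,
and is a conic if it has $q+1$. Let $k\ge4$ and $n\ge q+1$. Then $q\ge1000$ and
$$
q+k-1-n\le k-2\le2(k-3)\le(k-3)\sqrt q/13 .
$$
So Theorem \ref{thm-structure} applies, and the code is a GRS code.

Suppose now that $q-k\le q/500$. If $n\ge q+2$, puncture the code to length $q+2$. The dual is then an MDS
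code of length $q+2$ and dimension $k'=q+2-k$, with $1\le k'-2\le q/500$. This contradicts the first part.
If $n=q+1$, the dual has dimension $k'=q+1-k$, with $0\le k'-2\le q/500$. It is a GRS code by the first
part, and hence so is the code itself.
\end{proof}

\begin{corollary}\label{cor-cyclic}
Let $q$ be odd, and let $k=2h-1$ satisfy the hypotheses of Theorem \ref{thm-mds}. Then no MDS code of
dimension $k$ over $\gf(q)$ is longer than the cyclic code $\C_h$, and every MDS code with the parameters of
$\C_h$ is equivalent to $\C_h$.
\end{corollary}

\begin{proof}
This follows from Theorem \ref{thm-mds}, as all $[q+1,k]$ GRS codes are equivalent.
\end{proof}

Theorem \ref{thm-structure} also gives information in the dimensions that Theorem \ref{thm-mds} does not
reach. The first statement below should be compared with the classical bound $n\le q+k-1$.

\begin{corollary}\label{cor-all}
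Let $q$ be odd, and let $\C$ be an $[n,k]$ MDS code over $\gf(q)$ with $k\ge4$.
\begin{enumerate}
\item Either $n\le q+1$ or $n<0.998\,q+k-1$.
\item If $k\ge3+\sqrt q/38$ and $n\ge0.998\,q+k-1$, then $\C$ is a GRS code.
\end{enumerate}
\end{corollary}

\begin{proof}
Put $t=q+k-1-n$. The inequality $n\ge0.998\,q+k-1$ means that $t\le q/500$. Suppose that it holds and that
$n\ge q+2$. Then $q\ge500$ by (\ref{eqn-sizes}), and $t\le k-3\le(k-3)\sqrt q/13$. Theorem
\ref{thm-structure} gives $n\le q+1$, a contradiction. This proves 1). In 2) we have
$(k-3)\sqrt q/13\ge q/494\ge t$, so Theorem \ref{thm-structure} applies.
\end{proof}

\begin{example}
Let $q=3^{20}$. The result of \cite{BL18} gives the MDS conjecture for $k\le39368$. Theorem \ref{thm-mds}
gives it for $k\le6973570$.
\end{example}

\begin{example}
Let $q=10007^2$. The result of \cite{BDB12} gives the MDS conjecture for $k\le20012$. Theorem \ref{thm-mds}
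gives it for $k\le200282$.
\end{example}

\begin{example}
Glynn \cite{Glynn86} found a $[10,5]$ MDS code over $\gf(9)$ that is not a GRS code. So the second conclusion
of Theorem \ref{thm-mds} does not hold for all odd $q$ and all $k$.
\end{example}

\section{Concluding remarks}

The main results of this paper are Theorems \ref{thm-structure} and \ref{thm-mds}. For every odd prime power
$q$, they have the following consequences.
\begin{itemize}
\item The MDS conjecture holds for a positive proportion of all dimensions, independent of $q$ and of the
characteristic.
\item In those dimensions the MDS code of length $q+1$ is unique up to equivalence.
\item Once $k\ge3+\sqrt q/38$, every MDS code whose length is within $q/500$ of the bound $q+k-1$ is a GRS
code.
\end{itemize}

The full conjecture remains open, and the method has two limits. The constant $1/500$ has not been optimized,
but the construction of $\Phi$ already needs $t\le q/3$, whereas the full conjecture needs $t$ up to about
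$q/2$. Also, the proof uses odd characteristic in Lemmas \ref{lem-Phi}, \ref{lem-gap}, \ref{lem-derivative}
and \ref{lem-upper}. For even $q$ the form $\Phi$ is a square, so there are no curves $\Gamma_P$ to compare.
It would be valuable to find a substitute for Proposition \ref{prop-contacts} in characteristic two, which
is the setting of the codes in \cite{TWD}.

\end{document}
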